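\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bK}{\mathbb K}
\newcommand{\bA}{\mathbb A}
\newcommand{\sD}{\mathsf D}
\newcommand{\HP}{\mathit{HP}}
\newcommand{\CP}{\mathit{CP}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\gv}{\operatorname{gv}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Real structures on periodic cyclic homology]{Real structures on periodic cyclic homology\\ and on the quantum connection}
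\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the periodic cyclic homology of every smooth and proper dg algebra over $\bC$ has a canonical real structure. It is functorial, multiplicative, parallel for the Gauss--Manin connection, and equal to the usual one for projective varieties. Through symplectic cohomology relative to a smooth anticanonical divisor, this yields a reality theorem for the Stokes data of quantum connections.
\end{abstract}

\section{Introduction}

\subsection{Background}
Let $M$ be a closed monotone symplectic manifold, with a smooth anticanonical divisor $D$ whose complement is Weinstein. Any Fano variety with a smooth anticanonical section is an example. Pomerleano and Seidel \cite{PS24} computed the equivariant deformed symplectic cohomology $\mathit{SH}^*_{u,q}(M,D)$, and showed that inverting $q$ turns it into the quantum connection
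\begin{equation}\label{eq:quantum}
\nabla_{\partial_q}=\partial_q+q^{-1}c_1(M)\ast_q \quad\text{on } H^*(M;\bC)[q^{\pm1}].
\end{equation}
They used this in \cite{PS23} to build a noncommutative mirror: a family of smooth and proper dg algebras, whose periodic cyclic homology is the Fourier--Laplace transform of $\mathit{SH}^*_{u,q}(M,D)$. Reduction mod $p$ controls the local behaviour of the resulting Gauss--Manin connection \cite{PVV,PS23,PS26} (see also \cite{Chen24,Chen26}). As pointed out in \cite[Section 1.2]{PS23}, little is known about its global monodromy, which governs the Stokes data of \eqref{eq:quantum}.

What is missing is Betti cohomology. Katzarkov, Kontsevich and Pantev \cite{KKP} predicted that the periodic cyclic homology of any smooth and proper dg algebra over $\bC$ has a natural rational structure. Kaledin \cite{Kaledin} discusses the real version, as the counterpart of the $p$-adic Frobenius at the infinite place. Blanc \cite{Blanc} constructed a candidate from topological $K$-theory. His lattice conjecture, that this candidate has the right size, is known for varieties \cite{Blanc}, for certain quotient stacks \cite{HLP} and for connective proper dg algebras \cite{Konovalov}, among other cases. To our knowledge, neither a rational nor a real structure has been constructed in general.

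\subsection{Results}
We solve the problem over $\bR$. Write $\HP(A)$ for periodic cyclic homology, made $\bZ/2$-graded by setting the periodicity variable $u$ equal to $2\pi i$. A \emph{family of $A$-modules} over a closed oriented manifold $\Sigma_0$ is a dg module $K$ over $A\otimes C^\infty(\Sigma_0)$ which is perfect over $C^\infty(\Sigma_0)$. It induces a map $\HP(A)\to H^*(\Sigma_0;\bC)$. Integrating over $\Sigma_0$ gives the period $\per_K:\HP(A)\to\bC$.

\begin{theorem}\label{th:main}
For every smooth and proper dg algebra $A$ over $\bC$, there is a canonical antilinear involution $c$ of $\HP(A)$, which preserves parity and has the following properties.

(i) It commutes with the maps induced by perfect bimodules, and with the K\"unneth isomorphism.

(ii) For any family of modules, $\per_K(ca)=\overline{\per_K(a)}$. In particular, if $A$ describes the derived category of a smooth projective variety $Y$, then $c$ is complex conjugation on $\HP(A)\cong H^*(Y;\bC)$.

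(iii) In a smooth and proper family over a smooth affine curve, $c$ commutes with Gauss--Manin parallel transport. Hence, the monodromy representation is defined over $\bR$.
\end{theorem}

Consider a connection on $\bC^*$ which is regular at $q=0$ and of unramified exponential type at $q=\infty$. A \emph{real Betti structure} is a real form of its local system of flat sections, for which the Stokes filtrations at $\infty$ are defined over $\bR$. This is the rationality axiom of \cite{KKP}, with real coefficients.

\begin{theorem}\label{th:quantum}
Let $(M,D)$ be as above, and $\mathcal Q$ the even or odd part of \eqref{eq:quantum}.

(i) In each degree, the Fourier--Laplace transform of $\bC[u^{\pm1}]\otimes_{\bZ[u]}\mathit{SH}^*_{u,q}(M,D)$ has real monodromy.

(ii) There are subconnections $\mathcal Q_1\subset\mathcal Q_2\subset\mathcal Q$ such that $\mathcal Q_2/\mathcal Q_1$ has a real Betti structure, while $\mathcal Q_1$ and $\mathcal Q/\mathcal Q_2$ are direct sums of rank one connections $\partial_q+\lambda$.
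\end{theorem}

\begin{corollary}\label{th:reducible}
The whole of $\mathcal Q$ has a real Betti structure if it is completely reducible, or if it has no subconnection or quotient of the form $\partial_q+\lambda$. The first case occurs whenever quantum multiplication by $c_1(M)$ has distinct eigenvalues.
\end{corollary}

\begin{remark}
We do not obtain a rational structure, and make no claim about purity of the Hodge filtration. Nor do we identify the real structure in Theorem \ref{th:quantum} with the one predicted by the Gamma class \cite{Iritani,KKP}. The rank one pieces appear because Theorem \ref{th:main} does not apply to the singular fibres of the mirror.
\end{remark}

Here is the idea of the proof. Taking adjoints turns a finite-dimensional $A$-module with differential $Q$ into a module over $\bar A^{\mathrm{op}}$ with differential $Q^*$. We want to do that to only one side of the diagonal bimodule. To make room, we replace the diagonal by a long tensor product of resolutions of itself, with the two actions at opposite ends. We then let the differential turn gradually from $Q$ into $Q^*$ along this chain. The outcome is not a bimodule, but it is close enough to one to have a Chern character, and that defines $c$.

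This is modelled on the topological--antitopological fusion of Cecotti and Vafa \cite{CV}. The character is that of Quillen \cite{Quillen} and Jaffe--Lesniewski--Osterwalder \cite{JLO}, in the dg form studied in \cite{GL}. The use of approximate representations is in the spirit of \cite{CH}. The use of a contracting endomorphism to establish convergence is reminiscent of Dwork's theory.

Section \ref{sec:cyclic} fixes conventions. Section \ref{sec:models} constructs the contracting endomorphism, and Section \ref{sec:gevrey} derives growth estimates for cyclic chains from it. Section \ref{sec:almost} defines the character of an approximate module. The main construction is in Section \ref{sec:chains}, and Section \ref{sec:proofs} deduces the theorems.

\section{Cyclic homology\label{sec:cyclic}}
This section collects standard material, in the form we need. All dg algebras are unital and $\bZ$-graded, and commutators and tensor products are graded. The ground ring $\bK$ is $\bC$, except when we discuss families; there we use semi-free representatives.

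\subsection{Conventions}
Let $C(A)$ be the normalized Hochschild complex. With $m_j=|a_0|+\sum_{i=1}^j(|a_i|-1)$, the differential is
\begin{equation}
\begin{aligned}
b(a_0[a_1|\cdots|a_n])={}&da_0[a_1|\cdots|a_n]-\textstyle\sum_j(-1)^{m_{j-1}}a_0[\cdots|da_j|\cdots]\\
&+(-1)^{m_0}a_0a_1[a_2|\cdots]+\textstyle\sum_{0<j<n}(-1)^{m_j}a_0[\cdots|a_ja_{j+1}|\cdots]\\
&-(-1)^{(|a_n|-1)m_{n-1}}a_na_0[a_1|\cdots|a_{n-1}].
\end{aligned}
\end{equation}
Connes' operator $B$ is the sum of the chains $1[a_j|\cdots|a_n|a_0|\cdots|a_{j-1}]$, with Koszul signs. The graded complex $\CP(A)$ consists of Laurent series $\sum_k u^k\alpha_k$, where $|u|=2$, with differential $\partial=b+uB$. Dividing its cohomology by $u-2\pi i$ gives $\HP(A)$.

The K\"unneth map is $\alpha\times\beta=\mathit{sh}(\alpha,\beta)+u\,\mathit{sh}'(\alpha,\beta)$, see \cite[Section 4.3]{Loday} and \cite{GJ}. Here $\mathit{sh}$ is the shuffle product. Up to an overall sign, $\mathit{sh}'$ is the Koszul-signed sum of the chains $1[\cdots]$ obtained by shuffling a cyclic permutation of $(a_0,\dots,a_p)$ with one of $(b_0,\dots,b_{p'})$, so that $a_0$ precedes $b_0$. This makes $\HP$ a symmetric monoidal functor on smooth and proper dg algebras, with perfect bimodules as morphisms. Since such algebras are dualizable, the diagonal $A\otimes A^{\mathrm{op}}$-module $\Delta$ gives a nondegenerate pairing $\per_\Delta(a\times a')$ (compare \cite{Shklyarov}).

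Write $A^*=\bar A^{\mathrm{op}}$. Reversal of order,
\begin{equation}
(u^ka_0[a_1|\cdots|a_n])^\dag=(-1)^{k+n}(\text{Koszul sign})\,u^k\bar a_0[\bar a_n|\cdots|\bar a_1],
\end{equation}
is an antilinear chain isomorphism. It induces $\dag:\HP(A)\to\HP(A^*)$, which is compatible with $\times$ and satisfies $\dag\dag=1$.

\subsection{Matrix morphisms}
A \emph{matrix morphism} $f=(W,\delta,\rho):A\to A'$ with curvature $\sigma\in\bK$ consists of a finite-dimensional graded vector space $W$, an odd element $\delta\in\mathrm{End}(W)\otimes A'$, and a parity-preserving homomorphism $\rho:A\to\mathrm{End}(W)\otimes A'$, such that
\begin{equation}\label{eq:matrix}
d\delta+\delta^2=\sigma,\qquad d\rho(a)+[\delta,\rho(a)]=\rho(da).
\end{equation}
Maps of dg algebras are the case $W=\bC$, $\delta=0$. One composes matrix morphisms by applying the second $\rho$ to the matrix entries of the first morphism, and adding the two $\delta$'s. The curvatures add.

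Call $f$ \emph{flat} if $\sigma=0$, $|\delta|=1$, $\rho$ preserves degrees, and $\delta$ is block triangular with diagonal blocks defined over $\bK$. Then $W\otimes A'$ is a bimodule, whose underlying right module is a finite twisted complex. The induced chain map is (compare \cite{PP})
\begin{equation}\label{eq:push}
f_*(a_0[a_1|\cdots|a_n])=\mathrm{Str}\sum_{i_0,\dots,i_n}\rho(a_0)\big[(-\delta)^{\otimes i_0}|\rho(a_1)|(-\delta)^{\otimes i_1}|\cdots|\rho(a_n)|(-\delta)^{\otimes i_n}\big].
\end{equation}
Here $\mathrm{Str}$ is the generalized supertrace, a signed sum over closed paths of matrix indices. The sum is finite by triangularity. The formula also makes sense for a formal deformation of a flat morphism with nonzero curvature. It remains a chain map, since $\partial f_*-f_*\partial$ consists of terms with an entry $d\delta+\delta^2$, and those vanish in the normalized complex.

\subsection{First order variation}
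Adjoin an even variable $\nu$ with $\nu^2=0$, and regard $A[\nu]$ as a $\bK$-algebra. Let $\CP^{(1)}(A)\subset\CP(A[\nu])$ be the part in which exactly one entry, called the marked one, is a multiple of $\nu$. Forgetting the mark is a chain map $\mu:\CP^{(1)}(A)\to\CP(A)$. The Cartan formula for $\nu\partial_\nu$ \cite[Section 4.1]{Loday} gives a natural contraction of $\CP^{(1)}(A)$,
\begin{equation}
I=u^{-1}I_0+I_1,\qquad [\partial,I]=1.
\end{equation}
Here $I_0(a_0[a_1|\cdots|a_n])=(-1)^{(|a_n|-1)m_{n-1}}a_na_0[a_1|\cdots|a_{n-1}]$ if $n>0$ and $a_n$ is marked, and zero otherwise. The operator $I_1$ is a signed sum of some of the terms of $B$.

Suppose that $d$ depends on a parameter $t$, and give $A[\nu]$ the differential $d+\nu\dot d$. This adds a component $\partial^{(1)}:\CP(A)\to\CP^{(1)}(A)$ to $\partial$. The Gauss--Manin connection \cite{Getzler} is
\begin{equation}
\nabla=\partial_t+\mu I\partial^{(1)}.
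\end{equation}
Equivalently, $\nabla[\alpha]=[\dot\alpha-\mu\alpha^{(1)}]$, where $\alpha+\alpha^{(1)}$ is any lift of $\alpha$ to a cycle modulo doubly marked chains (compare \cite[Section 3]{PVV}). That description shows that $\times$ and $\dag$ are horizontal.

\begin{lemma}\label{th:cartan}
Let $f_t$ be a family of matrix morphisms between fixed dg algebras, with curvature $\sigma(t)$, or a family of dg algebra maps between varying ones. Let $f_*^{(1)}$ be the singly marked part of $(f+\nu\dot f)_*$, and $H=\mu If^{(1)}_*$. Then
\[
[\partial,H]=\nabla f_*-f_*\nabla-u^{-1}\dot\sigma f_*.
\]
\end{lemma}

\begin{proof}
We have $[\partial,H]=\mu f_*^{(1)}-\mu I[\partial,f_*^{(1)}]$, and $\mu f^{(1)}_*$ is the $t$-derivative of $f_*$. In the first case, $[\partial,f_*^{(1)}]=\dot\sigma\,\mathit{ins}\circ f_*$, where $\mathit{ins}$ inserts $\nu$ after $a_j$ with sign $(-1)^{m_j}$, for each $j$. By inspection, $\mu I\circ\mathit{ins}=u^{-1}$. In the second case, $[\partial,f^{(1)}_*]=f_*\partial^{(1)}-\partial^{(1)}f_*$, and $f_*$ commutes with $\mu I$.
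\end{proof}

\section{Finite models\label{sec:models}}
We replace $A$ by a finitely generated free algebra. On that algebra we construct a family of matrix endomorphisms which is nearly constant, and yet represents the identity of $A$ up to Bott periodicity.

\subsection{Models}
A \emph{finite cell} algebra is $P=\bK\langle x_1,\dots,x_m\rangle$, with $dx_i$ a polynomial in $x_1,\dots,x_{i-1}$. It is \emph{quadratic} if the $dx_i$ have only linear and quadratic terms. In that case $P$ is the cobar construction on the dual of a finite rank augmented dg algebra $\Lambda$, its Koszul dual.

Let $A$ be smooth and proper. A \emph{model} of $A$ is a finite cell algebra $P$, with morphisms $p:P\to A$ and $\iota:A\to P$ in the homotopy category of dg algebras, such that $p\iota=1$. We fix a dg algebra map $\pi:P\to P$ representing $\iota p$, so $\pi^2\simeq\pi$. Since $P$ is cofibrant, homotopic maps out of $P$ are connected by a polynomial one-parameter family of dg algebra maps. If $\bK\neq\bC$, we also require that $A$ be quasi-isomorphic to a finite free complex of $\bK$-modules.

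\begin{lemma}\label{th:model}
An augmented smooth and proper dg algebra has a quadratic model. The same holds Zariski locally for a family over a smooth curve.
\end{lemma}

\begin{proof}
$A$ is quasi-isomorphic to the cobar construction of its bar coalgebra. That coalgebra is the filtered union of the subcoalgebras $\sum_{i_1+\cdots+i_k\le n}F_{i_1}[1]\otimes\cdots\otimes F_{i_k}[1]$, where $F_1\subset\cdots\subset F_n$ are finitely generated saturated subcomplexes of the augmentation ideal with $F_iF_j\subset F_{i+j}$. These subcoalgebras are finite projective, hence locally free. By \cite[Corollary 2.13]{TV}, $A$ is homotopically finitely presented. So its identity factors through the cobar construction of one of them.
\end{proof}

For quadratic $P,P'$ with Koszul duals $\Lambda,\Lambda'$, let $P\boxtimes P'$ be the quadratic algebra with Koszul dual $\Lambda\otimes\Lambda'$. It has the generators $x_i$ of $P$ and $y_k$ of $P'$, as well as \emph{mixed} generators $z_{ik}$, with $dz_{ik}\equiv\pm[x_i,y_k]$ modulo mixed generators. Setting the mixed generators to zero defines a quasi-isomorphism \cite{Milgram,HPS}
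\begin{equation}\label{eq:milgram}
P\boxtimes P'\longrightarrow P\otimes P'.
\end{equation}
Hence, if $P,P'$ are models of $A,A'$, then $P\boxtimes P'$ is a model of $A\otimes A'$. Similarly, $P^*$ is a model of $A^*$. The operation $\boxtimes$ is associative and symmetric, and commutes with $*$.

We need two standard facts about a finite cell algebra $P$.
\begin{itemize}\itemsep.3em
\item By cofibrancy, a $P$-module which is perfect over $\bK$ is quasi-isomorphic to a bounded complex of finite projective $\bK$-modules with a strict $P$-action. We call that a \emph{strict form}. The same applies over $C^\infty(\Sigma_0)$.
\item By the two-term resolution of the diagonal of $P$, derived morphisms between flat matrix morphisms $f_0,f_1$ out of $P$ are computed by pairs consisting of a matrix and a matrix-valued derivation of $P$. A cocycle is the same as an off-diagonal block which makes $f_0[1]\oplus f_1$ into a flat matrix morphism, and this represents the mapping cone. The same applies to strict forms.
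\end{itemize}

The \emph{length} of a monomial is its number of letters. If commuting variables $w^{\pm1},s$ have been adjoined, we add the absolute values of their exponents. For a general element, $\len$ is the maximal length of the monomials that occur, and $\|\cdot\|$ is the $\ell^1$-norm of the coefficients. Whenever norms are used, $\bK$ is one of $\bC$, $C^0[0,1]$, $C^1[0,1]$. In the last two cases, all data are pulled back from an algebraic family along a smooth path.

\subsection{Curved deformations}
\begin{lemma}\label{th:curve}
Let $f$ be a flat matrix morphism out of a finite cell algebra. Let $k$ be a matrix of degree $-1$ with $dk+[\delta,k]=1$. Then $f$ extends to a matrix morphism $f_\sigma$ over $\bK[[\sigma]]$, where $|\sigma|=2$, with curvature $\sigma$.
\end{lemma}

\begin{proof}
The element $k^2$ is closed for $d+[\delta,\cdot]$. Let $g=\sigma-\sigma^2k^2+\cdots$ be the solution of $g+g^2k^2=\sigma$. Set
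\begin{equation}\label{eq:curve}
\delta_\sigma=\delta+gk,\qquad d_\sigma=d+[\delta_\sigma,\cdot],\qquad k_\sigma=k(1+2gk^2)^{-1}.
\end{equation}
Then $d\delta_\sigma+\delta_\sigma^2=\sigma$, $d_\sigma^2=0$ and $d_\sigma k_\sigma=1$. Define inductively
\begin{equation}\label{eq:curve2}
\rho_\sigma(x_i)=\rho(x_i)+k_\sigma\big(\rho_\sigma(dx_i)-d_\sigma\rho(x_i)\big).
\end{equation}
The expression in brackets vanishes for $\sigma=0$, and is $d_\sigma$-closed by induction. Hence $d_\sigma\rho_\sigma(x_i)=\rho_\sigma(dx_i)$.
\end{proof}

Call a flat matrix morphism \emph{triangular} if $W$ splits into levels $0,\dots,\ell$, so that $\delta$ and the $\rho(x_i)$ do not decrease the level, and their level-preserving parts have entries in $\bK$. Let $\psi$ be an odd elementary matrix on $\bC^{1|1}$.

\begin{proposition}\label{th:family}
For any model $P$, there is a flat matrix morphism $f:P\to P[w,s]$, which is the cone of an endomorphism. After inverting $w$, it has an extension $f_\sigma$ with curvature $\sigma$, such that:

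(i) the coefficients of $\sigma^j$ in $\delta_\sigma$ and $\rho_\sigma(x_i)$ have length $\le C(j+1)$ and norm $\le C^{j+1}$;

(ii) for $s=0$, up to a direct summand independent of $w$, it is a morphism $f^0_\sigma$ which is triangular at $\sigma=0$;

(iii) for $s=1$, up to a direct summand independent of $w$, it is $(\bC^{1|1},\,w\psi+\sigma w^{-1}\psi^*,\,\pi)$.
\end{proposition}

\begin{proof}
By properness, the left $P$-module $A$ has a finite free strict form $V$. Let $\Pi$ be the $P$-bimodule defined by $\pi$. By smoothness, the diagonal of $A$ lies in the thick closure of $A\otimes A$. Restricting along $p$ on the left and inducing along $\iota$ on the right shows that $\Pi$ lies in the thick closure of $V\otimes P$. So $\Pi$ is a retract of a finite iterated cone $\Psi$ of shifts of $V\otimes P$, and $\Psi$ is triangular.

Write $i:\Pi\to\Psi$ and $r:\Psi\to\Pi$ for the derived morphisms with $ri=1$. Consider the endomorphism
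\[
e_s=\begin{pmatrix}(1-s)i\\ s\end{pmatrix}\begin{pmatrix}(1-s)(1+2s)r& s(3-2s)\end{pmatrix}
\]
of $\Psi\oplus\Pi$. The product in the opposite order is $1$, so $e_s$ is idempotent. Moreover, $e_0=ir\oplus0$ and $e_1=0\oplus1$. Choose cocycles representing $i$, $r$ and $ir$, and let $f$ be the cone of $1-e_s+we_s$. After inverting $w$, this is acyclic, so its underlying twisted complex has a contraction $k$.

Any two contractions differ by a coboundary. By linear interpolation, we can therefore prescribe $k$ at $s=0,1$. At those values, take it to be block diagonal, and to be the obvious contraction on the cones of $1_\Pi$, $1_\Psi$ and $w1_\Pi$. Lemma \ref{th:curve} now gives (ii) and (iii). Series with bounds as in (i) form a dg algebra containing $g$ and $k_\sigma$, so (i) follows from \eqref{eq:curve} and \eqref{eq:curve2}.
\end{proof}

\subsection{Contracting families}
We now give $\sigma$ numerical values, which reduces the grading to $\bZ/2$. Fix $r\geq1$. Let $\|\cdot\|_{2r}$ be the $\ell^1$-norm in which a word of length $m$ has weight $(2r)^m$. A series of finite norm can be evaluated on the ball of tuples $X=(X_i)$ of operators with $\|X_i\|\le r$. Since $mr^{m-1}\le(2r)^m$, the norm also bounds its Lipschitz constant on that ball. Call a family parametrized by the disc $|w|\le1$ \emph{radial} if it depends only on $|w|$.

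\begin{lemma}\label{th:contract}
For all sufficiently large $r$, there is a smooth family $\Phi(w)$, $|w|\le1$, of matrix morphisms from $P$ to its $\|\cdot\|_{2r}$-completion, with the following properties. Here $\chi=\kappa|w|^2$, and $0<\kappa<1$ and $L\geq1$ are constants.

(i) The curvature is $\sigma=\chi^L$. The elements $\delta$ and $\rho(x_i)$ differ from fixed scalar matrices by at most $C\chi$ in norm. The substitution $X\mapsto\rho(x)(X)$ preserves the ball of radius $r$, and has Lipschitz constant $\le1/2$.

(ii) Up to radial direct summands, $\Phi$ is smoothly homotopic to $(\bC^{1|1},\,w\psi+\sigma(w)w^{-1}\psi^*,\,\pi)$. Along the homotopy the curvature is nonnegative, and equal to $\kappa^L$ for $|w|=1$.
\end{lemma}

We call $\Phi$ a \emph{contracting family of radius $r$}.

\begin{proof}
Take $f^0_\sigma$, set $\sigma=\chi^L$, and conjugate by the matrix which is $\chi^a$ on level $a$. At order $\sigma^0$, the diagonal blocks are constant, and the other blocks acquire a positive power of $\chi$. At order $\sigma^j$ with $j\ge1$, we get factors $\sigma^j\chi^{-m}w^{-n}$ with $m\le\ell$ and $n\le2Cj$, by Proposition \ref{th:family}(i). Take $C\geq1$ and an integer $L\ge\ell+1+2C$. Then these factors are monomials in $w,\bar w$, of absolute value at most $\chi\kappa^j$. So for small $\kappa$ the series converge, together with their $w$-derivatives. Choosing first $r$ larger than the norms of the diagonal blocks, and then $\kappa$ small, gives (i).

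For (ii), first multiply $\sigma$ by a radial cutoff, so that it vanishes near $w=0$. Next, deform $\chi$ to $1$ in the conjugating matrix. Finally, add the missing summand and move $s$ from $0$ to $1$. Everything converges if $\kappa$ was small enough.
\end{proof}

\section{Growth of cyclic chains\label{sec:gevrey}}
Approximate modules can only be paired with cycles that satisfy growth conditions. We show that this entails no loss of information.

\subsection{The comparison theorem}
Let $P$ be a model, or the tensor product of two models. Extend length and norm to $C(P)$, using the basis of chains whose entries are monomials. In the normalized complex, the length of such a chain $a_0[a_1|\cdots|a_n]$ is at least $n$.

A series $\sum u^k\alpha_k\in\CP(P)$ is \emph{Gevrey} if $\len\alpha_k\le C(k+1)$ and $\|\alpha_k\|\le C^{k+1}k!$ for all $k\geq0$. An operator $\sum_{j\ge0}u^jF_j$, or a multiple of it by a power of $u$, is \emph{tame} if
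\begin{equation}
\len F_jx\le C(\len x+j+1),\qquad\|F_jx\|\le C^{\len x+j+1}j!\,\|x\|.
\end{equation}
Tame operators are closed under composition, and preserve Gevrey series. Examples are $\partial$, $\dag$, $\mu$, $I$, $\nabla$, the maps induced by dg algebra maps, and the homotopies of Lemma \ref{th:cartan} for polynomial families of such maps. The product $\times$ of Gevrey series is Gevrey. Write $\CP^G(P)$ for the Gevrey subcomplex.

\begin{proposition}\label{th:gevrey}
The inclusion induces an isomorphism $\pi_*H(\CP^G(P))\cong\pi_*H(\CP(P))$.
\end{proposition}

The proof depends on the following construction.

\begin{lemma}\label{th:short}
There is a tame chain map $T=\sum_{j\ge0}u^jT_j$ of degree zero, tamely homotopic to $\pi_*$, such that $\len T_jx\le C(j+1)$ for all $x$.
\end{lemma}

\begin{proof}
Suppose first that $P$ is a model. Apply Lemma \ref{th:cartan} to $f_\sigma$, with $\sigma$ as the parameter. Let $G:\CP(P)\to\CP(P[w^{\pm1},s])$ be obtained from $H$ by the formal Laplace transform $\sigma^j\mapsto j!\,u^{j+1}$. That transform takes $\partial_\sigma\phi-u^{-1}\phi$ to $-\phi(0)$, so $[\partial,G]=-f_*$. But $f_*=0$, because $f$ is the cone of an endomorphism, and its two diagonal blocks cancel in the supertrace.

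Next, apply Lemma \ref{th:cartan} to the family of maps which evaluate $w$, and take the residue at $w=0$ of the homotopy. Since derivatives have no residue, the result is an odd chain map $\mathit{Res}:\CP(P[w^{\pm1},s])\to\CP(P[s])$. Let $T^s$ be the evaluation at $s$ of $u\,\mathit{Res}\circ G$. This has degree zero, and involves no negative powers of $u$. Summands of $f_\sigma$ which are independent of $w$ do not contribute to it.

\emph{Tameness.} The coefficient of $\sigma^j$ in \eqref{eq:push}, applied to a chain of length $m$, involves $O(m+j+1)$ matrix factors. Indeed, the number of consecutive insertions of $\delta|_{\sigma=0}$ is bounded. By Proposition \ref{th:family}(i), $G$ is therefore tame. So is $\mathit{Res}$, and $T^0$ is tamely homotopic to $T^1$.

\emph{The case $s=1$.} The supertrace forces the entries $w$ and $w^{-1}$ to be inserted equally often, and at least once. Any of these that remain inside the bracket when $w$ is evaluated give zero. An application of $I_0$ removes one entry from the bracket, and $I_1$ removes none. Hence, the only surviving term has the form $\pi(a_0)[\pi(a_1)|\cdots|\pi(a_n)|w|\nu w^{-1}]$, with $I_0$ applied twice. Those two applications contribute the constant sign $(-1)^{m_n-1}(-1)^{m_n}$. Therefore $T^1=\pm\pi_*$, and we set $T=\pm T^0$ accordingly.

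\emph{The case $s=0$.} A term contributing to $T_j$ has total order at most $j+1$ in $\sigma$, before differentiation. Follow its closed path of matrix indices. The level can only decrease at factors of positive order in $\sigma$, and there are at most $j+1$ of those. So it increases at most $\ell(j+1)$ times. All other factors are scalars. This bounds the length by $C(j+1)$.

For $P=P_1\otimes P_2$, apply the construction to $f_\sigma\otimes\mathit{id}$ and to $\mathit{id}\otimes f_\sigma$, and compose the results. Each of the two operators bounds the number of letters from one factor, and does not increase the number from the other.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:gevrey}]
Write $T=T_0+T_+$. For $j_1+\cdots+j_m=j$ with all $j_i\geq1$, Lemma \ref{th:short} gives
\[
\|T_{j_1}\cdots T_{j_m}x\|\le C^{\len x+j}j_1!\cdots j_m!\,\|x\|,
\]
for a larger $C$. There are at most $2^j$ such decompositions of $j$, so $(1-T_+)^{-1}$ is tame. The image of $T_0$ has bounded length, hence lies in finitely many degrees. Thus $T_0$ takes any homogeneous series to a finite sum. It follows that $1-T$ is bijective on $\CP/\CP^G$. On the cohomology of that quotient, $\pi_*$ is idempotent and $1-\pi_*$ is invertible, so $\pi_*=0$. The long exact sequence finishes the proof.
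\end{proof}

\subsection{Canonical lifts}
Let $P$ be a model of $A$. By Proposition \ref{th:gevrey}, each $a\in H(\CP(A))$ has a unique $\pi_*$-invariant lift $\gv(a)\in H(\CP^G(P))$ which maps to $\iota_*a$. Uniqueness has the following consequences.
\begin{enumerate}[label=(G\arabic*)]\itemsep.3em
\item\label{G1} If $\phi:A_1\to A_2$ and $g:P_1\to P_2$ satisfy $g\iota_1\simeq\iota_2\phi$, then $g_*\gv(a)=\gv(\phi_*a)$. Indeed, $\pi_2g\pi_1\simeq g\pi_1$.
\item\label{G2} We have $\gv(a^\dag)=\gv(a)^\dag$. By the same argument as in \ref{G1}, the map \eqref{eq:milgram} takes $\gv(a\times a')$ to $\gv(a)\times\gv(a')$.
\item\label{G3} Let $a$ be a horizontal section along a path, and $\alpha$ a representative of $\gv(a)$ over $C^1[0,1]$. Then $\nabla\alpha$ is a Gevrey boundary over $C^0[0,1]$. Indeed, by Lemma \ref{th:cartan} its class is $\pi_*$-invariant, and maps to $\iota_*\nabla a=0$.
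\end{enumerate}

\section{Approximate modules\label{sec:almost}}
The main point of this section is uniformity. The accuracy required of an approximate module does not depend on its rank, or on the dimension of its parameter space.

\subsection{The character}
\begin{definition}
An $\epsilon$-module over $P$, of size $(r,\gamma)$ with $r\geq1$ and $\gamma>0$, consists of: a compact oriented manifold with corners $\Sigma$; a $\bZ/2$-graded Hermitian bundle $E\to\Sigma$ with a unitary connection; an odd endomorphism $\sD$; and a parity-preserving homomorphism $\rho:P\to\mathrm{End}(E)$. These must satisfy
\[
\|\rho(x_i)\|\le r,\quad\|[\sD,\rho(x_i)]-\rho(dx_i)\|\le\epsilon,\quad\Re\sD^2\ge-\epsilon,\quad\Re\sD^2|_{\partial\Sigma}\ge\gamma,
\]
where $\Re$ denotes the selfadjoint part.
\end{definition}

Let $\bA$ be the sum of the connection and $\sD$. Set $F=\bA^2$ and $\omega(a)=[\bA,\rho(a)]-\rho(da)$. For $\hbar>0$, define $J_\hbar:C(P)\to\Omega^*(\Sigma)$ by
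\begin{equation}\label{eq:jlo}
J_\hbar(a_0[a_1|\cdots|a_n])=\hbar^{-n}\int\str\big(\rho(a_0)e^{-s_0F/\hbar}\omega(a_1)e^{-s_1F/\hbar}\cdots\omega(a_n)e^{-s_nF/\hbar}\big).
\end{equation}
The integral is over the simplex $s_j\geq0$, $\sum s_j=1$.

\begin{lemma}\label{th:jlo}
We have $dJ_\hbar=J_\hbar(b+\hbar B)$. Moreover,
\begin{equation}\label{eq:bound}
|J_\hbar(x)|\le C_E\,(2r)^{\len x}\|x\|\,e^{4\epsilon/\hbar},
\end{equation}
with an extra factor $e^{-\gamma/\hbar}$ wherever $\Re\sD^2\ge\gamma$. The constant $C_E$ is independent of $x$ and $\hbar$.
\end{lemma}

\begin{proof}
Apply $[\bA,\cdot]$ inside the supertrace, using
\[
[\bA,\rho(a)]=\omega(a)+\rho(da),\qquad[\bA,\omega(a)]=[F,\rho(a)]-\omega(da).
\]
The term with $\omega(a_0)$ is $\hbar J_\hbar B$, by cyclicity of the supertrace. The terms containing $da_j$ give the first line of $b$. An insertion $[F,\rho(a_j)]$ is a derivative in the simplex variables. Integrating it multiplies $\rho(a_j)$ into its two neighbours. Since $\omega(aa')=\omega(a)\rho(a')+(-1)^{|a|}\rho(a)\omega(a')$, this gives the rest of $b$.

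For the estimate, let all operators act on $\Lambda^*T^*\Sigma\otimes E$. Rescale a metric on $\Sigma$ so that the parts of $F$ and $\omega(x_i)$ of positive form degree have norm $\le\epsilon$. Then $\Re F\ge-2\epsilon$, and $\|\omega(a)\|\le2\epsilon(2r)^{\len a}$ for a monomial $a$. The simplex has volume $1/n!$, and $(2\epsilon/\hbar)^n/n!\le e^{2\epsilon/\hbar}$.
\end{proof}

Given a homogeneous Gevrey series $\alpha$, choose $R$ with $(2r)^{\len\alpha_k}\|\alpha_k\|\le R^{k+1}k!$ for $k\geq0$. Define
\begin{equation}\label{eq:truncated}
\mathcal I(E,\alpha;\hbar)=\Big(\frac{\hbar}{2\pi i}\Big)^{(\dim\Sigma-|\alpha|)/2}\int_\Sigma\;\sum_{k\le1/(eR\hbar)}\hbar^kJ_\hbar(\alpha_k).
\end{equation}
This vanishes unless the exponent is an integer. Call a function of $\hbar$ \emph{negligible} if it is $O(e^{-\lambda/\hbar})$ for some $\lambda>0$.

In the range of summation, $(\hbar R)^kk!\le e^{-k}$. Suppose that $4\epsilon<\min(\gamma,1/(eR))$. By \eqref{eq:bound}, any fixed number of terms next to the cutoff is then negligible, and so is the restriction of the whole sum to $\partial\Sigma$. If $R$ is increased and the inequality still holds, the change in \eqref{eq:truncated} is negligible too. From now on, \emph{for small $\epsilon$} means: below a threshold which depends only on $(r,\gamma)$, and on the finitely many Gevrey series and dg algebra maps under discussion.

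\begin{lemma}\label{th:limit}
Let $\alpha$ be a Gevrey cycle. For small $\epsilon$, the limit of \eqref{eq:truncated} as $\hbar\to0$ exists. It is constant in smooth families of $\epsilon$-modules. It vanishes if $\alpha$ is a Gevrey boundary, or if $\Re\sD^2\geq\gamma$ everywhere.
\end{lemma}

\begin{proof}
For a Gevrey boundary, \eqref{eq:truncated} is negligible by Lemma \ref{th:jlo} and Stokes' theorem. The same argument on $\Sigma\times\bR$ shows that the derivative of \eqref{eq:truncated} along any smooth variation of the module is negligible.

Consider the variation $E^\lambda$ given by $\lambda\sD$ and $\lambda^{|x_i|}\rho(x_i)$. Rescaling $j$-forms by $\lambda^j$ shows that, for a fixed cutoff,
\[
\mathcal I(E^\lambda,\alpha;\lambda^2\hbar)=\mathcal I(E,\alpha;\hbar).
\]
Differentiating at $\lambda=1$, we find that $\partial_\hbar\mathcal I$ is negligible. The jumps at $\hbar=1/(eRk)$ decay exponentially in $k$. Hence the limit exists. The last assertion follows from \eqref{eq:bound}.
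\end{proof}

Suppose that $P$ is a model of $A$, and write $\langle E,a\rangle$ for the limit when $\alpha$ represents $\gv(a)$. Multiplying $\alpha$ by $u$ multiplies the limit by $2\pi i$. Since $\HP(A)$ is finite-dimensional, we obtain for small $\epsilon$ a linear functional on $\HP(A)$, the \emph{character} of $E$.

If $E$ is the strict form of a family of $A$-modules $K$, only finitely many terms contribute, for degree reasons. In that case \eqref{eq:jlo} is the usual superconnection formula for the map to de Rham cohomology, and the character is $\per_K$.

\subsection{Properties}
Set $\eta_k=(-1)^{k(k+1)/2}$. The \emph{adjoint} $E^*$ is the $\epsilon$-module over $P^*$ with operator $\sD^*$ and action $\bar a\mapsto\eta_{|a|}\rho(a)^*$.

\begin{lemma}\label{th:properties}
For small $\epsilon$, the following hold.

(i) For $g$ and $\phi$ as in \ref{G1}, the pullback $gE$ satisfies $\langle gE,a\rangle=\langle E,\phi_*a\rangle$.

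(ii) $\langle E^*,a^\dag\rangle=\overline{\langle E,a\rangle}$.

(iii) Regard $E_1\otimes E_2$ as a module over $P_1\boxtimes P_2$, on which the mixed generators act trivially. Then $\langle E_1\otimes E_2,a_1\times a_2\rangle=\langle E_1,a_1\rangle\langle E_2,a_2\rangle$.

(iv) Along a smooth path in an algebraic family of models, $\langle E_t,a(t)\rangle$ is constant, for any smooth family of $\epsilon$-modules $E_t$ and horizontal section $a(t)$.
\end{lemma}

\begin{proof}
(i) follows from \ref{G1} and $J^{gE}=J^Eg_*$.

(ii) Extend $*$ to forms as an anti-automorphism with $(dx)^*=-dx$. On $j$-forms, it is $\eta_j$ times complex conjugation. Applying it to \eqref{eq:jlo} reverses the order of the entries, and gives $J^{E^*}(\alpha^\dag)=\eta_{|\alpha|}J^E(\alpha)^*$ for $u=\hbar$. The sign $\eta_{|\alpha|}\eta_{\dim\Sigma}=(-1)^{(\dim\Sigma-|\alpha|)/2}$ is the one obtained by conjugating the prefactor in \eqref{eq:truncated}.

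(iii) By \ref{G2}, we may evaluate on $\alpha_1\times\alpha_2\in\CP^G(P_1\otimes P_2)$. Decomposing a product of simplices gives (compare \cite{Uuye})
\[
J(\mathit{sh}(\alpha_1,\alpha_2))=J(\alpha_1)\wedge J(\alpha_2),\qquad J(\mathit{sh}'(\alpha_1,\alpha_2))=\pm\tfrac12J(B\alpha_1)\wedge J(B\alpha_2).
\]
For the second formula, think of the entries as points on a circle. The integrand is invariant under rotating the points of either factor separately, so the condition that $a_0$ precede $b_0$ halves the integral. That term is negligible, because $B\alpha_i=-\partial(\partial_u\alpha_i)$ is a Gevrey boundary. Truncating before or after taking the product makes a negligible difference.

(iv) Take $\alpha$ as in \ref{G3}. The variation of $E$ contributes negligibly, as in Lemma \ref{th:limit}. It remains to consider $J(\dot\alpha)+\dot J(\alpha)$, where $\dot J$ comes from varying $d$ in the definition of $\omega$.

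Define $J^{(1)}$ on $\CP^{(1)}$ as in \eqref{eq:jlo}, with $(-1)^{m_{j-1}}\rho(a_j)$ in place of $\omega(a_j)$ at the marked entry, and as zero if $a_0$ is marked. Then $\dot J=J^{(1)}\partial^{(1)}$. Moreover, $J^{(1)}$ satisfies \eqref{eq:bound} up to a factor $\hbar^{-1}$. Apply the identity in Lemma \ref{th:jlo} to $P[\nu]$, with $\nu$ acting by $\lambda\nu$ for an additional parameter $\lambda$. The singly marked part of \eqref{eq:jlo} is $\lambda J\mu+d\lambda\wedge J^{(1)}$, so
\[
J\mu=dJ^{(1)}+J^{(1)}\partial.
\]
Since $\partial^{(1)}\alpha=\partial I\partial^{(1)}\alpha$, it follows that $J(\dot\alpha)+\dot J(\alpha)=J(\nabla\alpha)$, up to exact forms and terms next to the cutoff. By \ref{G3}, the integral is negligible, uniformly in $t$.
\end{proof}

The basic example, for $P=\bC$, is the \emph{Bott module} $\sD=w\psi+\sigma(w)w^{-1}\psi^*$ over the disc. The two-form part of $\str e^{-F/\hbar}$ is $\pm\hbar^{-2}e^{-\sigma/\hbar}w^{-1}dw\wedge d\sigma$, so the character is $\pm1$. We orient the disc so that it is $+1$. Tensoring with the Bott module multiplies \eqref{eq:jlo} by $\str e^{-F/\hbar}$, hence does not change characters.

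\section{Chains\label{sec:chains}}
In this section, $A$ and $A'$ are augmented smooth and proper dg algebras, with quadratic models $P,P'$ and Koszul duals $\Lambda,\Lambda'$. Let $K$ be a family of $A\otimes A'$-modules over $\Sigma_0$, in strict form over $P\boxtimes P'$ and with a Hermitian metric. From it, we construct a functional on $\HP(A^*\otimes A')$.

\subsection{Locality}
Consider a module over $P\boxtimes P'$ with curvature $\sigma$. Write $Q$ for its differential, and $X_i,Y_k,Z_{ik}$ for the actions of the generators. By Koszul duality, it is the same as a matrix morphism $P\to\Lambda'$, with components
\begin{equation}\label{eq:bold}
\textstyle\mathbf Q=Q+\sum_k\pm\lambda'_kY_k,\qquad\mathbf X_i=X_i+\sum_k\pm\lambda'_kZ_{ik}.
\end{equation}
Here $(\lambda'_k)$ is a basis of the augmentation ideal $\Lambda'_+$. We take norms using the regular representation of $\Lambda'$. Composition with a matrix morphism $(W,\delta,\rho)$ into $P$ produces a new module, namely
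\begin{equation}\label{eq:step}
\mathbf Q\longmapsto\mathbf Q+\delta(\mathbf X),\qquad\mathbf X\longmapsto\rho(x)(\mathbf X).
\end{equation}
We call this applying the morphism \emph{on the right}. Exchanging the roles of $P$ and $P'$, one can apply morphisms \emph{on the left}.

A \emph{block} $(\Phi^n,g)$ consists of $n$ successive applications of a contracting family, each with its own parameter disc, followed by a dg algebra map $g$ with $\pi g\simeq g$. A \emph{chain} is obtained from $K$ by applying at most one block on the left, and then at most two on the right. We allow three variations.
\begin{itemize}\itemsep.3em
\item In one block, the last $\Phi$ may be replaced by a stage of the homotopy from Lemma \ref{th:contract}(ii), or by one of the radial summands. Alternatively, $g$ may be replaced by a stage of the homotopy $\pi g\simeq g$.
\item If $K$ is a tensor product of two modules and there is no left block, the first block may use the tensor product of two models and of two contracting families.
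\item $K$ may have constant curvature $\sigma_0\geq0$.
\end{itemize}
The contracting families are chosen successively, each with a radius large enough for all of its possible inputs. The proof of Lemma \ref{th:local} shows that this can be done independently of the block lengths.

A chain is a module $K\otimes\bigotimes_jW_j$, parametrized by the product $\Sigma$ of $\Sigma_0$ and discs. Number the tensor factors, or \emph{sites}, by $j=-n',\dots,n$, with $K$ at $0$. By \eqref{eq:step}, the differential is a sum $Q=\sum_jQ_j$. Write $k\prec j$ if site $k$ was added before site $j$. Since curvatures add,
\begin{equation}\label{eq:local-mc}
\textstyle Q_j^2+\sum_{k\prec j}[Q_k,Q_j]=\sigma_j.
\end{equation}
At a site with a contracting family, let $\chi_j$ be the value of $\chi$ (the larger value, if there are two). For a suitable $L$, we have $\chi_j^L\le\sigma_j$. At the remaining sites, of which there are at most two, set $\chi_j=1$.

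Say that an operator is \emph{$C$-local at $j$} if it has norm $\le C$, and for every $m\geq0$ it lies within $C2^{-m}$ of an operator acting only on the sites $[j-m,j+m]$.

\begin{lemma}\label{th:local}
There is a constant $C$, independent of the block lengths and of the point of $\Sigma$, with the following properties. The operators $X_i$ are $C$-local at $n$, and the $Y_k$ are $C$-local at $-n'$. Each $Q_j$ is the sum of an operator of norm $\le C$ acting on site $j$, and one which is $C\chi_j$-local at $j$.
\end{lemma}

\begin{proof}
Consider one side, in the notation \eqref{eq:bold}. Any $m$ consecutive substitutions have Lipschitz constant $\le C2^{-m}$, since all but boundedly many of them are contractions. We use this in two ways.

First, replace their input by $0$. This changes the output by $O(2^{-m})$, and makes it act only on the last $m$ sites. If the initial $X$ is local at $0$, it follows that the operators $X$ after step $j$ are local at $j$. The statement about $Q_j$ then follows from Lemma \ref{th:contract}(i).

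Secondly, compare the initial tuple $\mathbf X$ with $X$. After $j$ steps, the $\Lambda'_+$-part of $\mathbf X$ is at most $C2^{-j}$ times its initial size. Step $j$ changes $Y$ by the $\Lambda'_+$-part of $\delta(\mathbf X)$. That has the same bound, and acts only on the sites constructed so far.

Apply these observations first to the left side, with $X$ and $Y$ exchanged. Afterwards, $Y$ is local at $-n'$, $X$ is local at $0$, and $\|Z\|\le C2^{-n'}$. In particular, the input for the right side is uniformly bounded. Now apply them to the right side. The $j$-th correction to $Y$ is $O(2^{-n'-j})$, so $Y$ remains local at $-n'$.
\end{proof}

\subsection{Twisting}
Fix $N$, and suppose that the chain has at most $9N$ sites. A \emph{profile} is a function $\theta$ from the sites to $[0,1]$, such that $|\theta_j-\theta_k|\le|j-k|/N$. It must be $0$ on the $N$ leftmost sites, and $1$ on the $N$ rightmost ones. Set
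\begin{equation}\label{eq:twist}
\sD=\sum_j\big((1-\theta_j)^2Q_j+\theta_j^2Q_j^*\big).
\end{equation}
Let $P^*\boxtimes P'$ act by $\bar x_i\mapsto\eta_{|x_i|}X_i^*$ and $y_k\mapsto Y_k$, with the mixed generators acting trivially. We call this the \emph{twisted chain}.

\begin{proposition}\label{th:twist}
The twisted chain is an $\epsilon$-module with $\epsilon=O(N^{-1/L})$. For large $N$, its size $(r,\gamma)$ is independent of $N$.
\end{proposition}

\begin{proof}
The operator $\sD-Q^*$ only involves terms $Q_j,Q_j^*$ with $j\le n-N$. Similarly, $\sD-Q$ only involves terms with $j\geq-n'+N$. By Lemma \ref{th:local}, the commutators $[\sD-Q^*,X_i^*]$, $[\sD-Q,Y_k]$ and $[X_i^*,Y_k]$ are therefore exponentially small in $N$. The untwisted chain satisfies the module equations exactly, so this gives the required estimates for all generators.

It remains to bound $\Re\sD^2$. Write $a=(1-\theta)^2$, $b=\theta^2$ and $v=\theta(1-\theta)$. Put $Q(a)=\sum_ja_jQ_j$, and similarly for $b$ and $v$. Then
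\[
\sD^2=Q(a)^2+(Q(b)^2)^*+[Q(a),Q(b)^*].
\]
From \eqref{eq:local-mc}, and from $a_jb_j=v_j^2$, we get
\begin{align*}
Q(a)^2&=\textstyle\sum_ja_j^2\sigma_j+\sum_{k\prec j}a_j(a_k-a_j)[Q_k,Q_j],\\
[Q(a),Q(b)^*]&=\textstyle[Q(v),Q(v)^*]+\sum_{j\ne k}(a_jb_k-v_jv_k)[Q_j,Q_k^*].
\end{align*}
The first formula also holds for $b$. The term $[Q(v),Q(v)^*]$ is an anticommutator, hence nonnegative. The coefficients in the double sums are $O(|j-k|/N)$. By Lemma \ref{th:local}, the brackets in those sums have norm at most $C(\chi_j+\chi_k)2^{-|j-k|/2}$.

Put $\sigma=\sum_j\sigma_j$. By H\"older's inequality, the total norm of the double sums is at most
\begin{equation}\label{eq:holder}
\frac CN\sum_j\chi_j\le\frac CN\big(2+(9N)^{1-1/L}\sigma^{1/L}\big)\le C'N^{-1/L}(1+\sigma).
\end{equation}
Since $a^2+b^2\geq1/8$, this gives
\begin{equation}\label{eq:accretive}
\Re\sD^2\ge\sigma/16-C'N^{-1/L}
\end{equation}
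for large $N$. At a point of $\partial\Sigma$, some disc parameter has $|w|=1$. There, $\sigma$ is bounded below by a positive constant independent of $N$.
\end{proof}

For large $N$, the twisted chain therefore has a character. Profiles form a convex set, so by Lemma \ref{th:limit}, the character does not depend on the profile.

\subsection{Moving the twist}
\begin{lemma}\label{th:remove}
Suppose that the profile is constant on a block $(\Phi^n,g)$, and remains a profile when the sites of that block are deleted. Then, for large $N$, replacing the block by $g$ alone does not change the character.
\end{lemma}

\begin{proof}
Apply the homotopy from Lemma \ref{th:contract}(ii) to the last site of the block. A radial summand at that site gives an orthogonal direct summand of the twisted chain. Its character vanishes, since the forms \eqref{eq:jlo} are pulled back from a space of smaller dimension.

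At the end of the homotopy, the twisted chain is a tensor product. One factor is the twisted chain with $(\Phi^{n-1},\pi g)$ in place of the block. The other is the twist \eqref{eq:twist} of the Bott module, or of two copies of it. That factor is deformed to the untwisted one by moving $\theta$ to $0$, so we can discard it. Now deform $\pi g$ to $g$, and repeat. By Proposition \ref{th:twist}, the same threshold for $N$ works at every stage.
\end{proof}

From now on, all blocks have length between $3N$ and $4N$. Write $\langle K;\Phi^n,g\rangle$ for the character of the twisted chain with one block, on the right. Suppose that $K$ is defined over $P_1$, that $\Phi_1$ is a contracting family for $P_1$, and that $g:P\to P_1$ satisfies $\pi_1g\simeq g$. If $\Phi$ has sufficiently large radius and $N$ is large, then
\begin{equation}\label{eq:slide}
\langle K;\Phi_1^{n_1},g\rangle=\langle gK;\Phi^n,\pi\rangle.
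\end{equation}
To see this, form the chain with the blocks $(\Phi_1^{n_1},g)$ and $(\Phi^n,\pi)$. Let the profile vary within either block, and delete the other one by Lemma \ref{th:remove}. A final pullback by $\pi$ has no effect, by Lemma \ref{th:properties}(i).

Taking $P_1=P$ and $g=\pi$ in \eqref{eq:slide} shows that $\langle K;\Phi_1^{n_1},\pi\rangle$ is eventually constant in $n_1$, and independent of $\Phi_1$. Define
\begin{equation}
h_K(a,a')=\langle K;\Phi^n,\pi\rangle(a^\dag\times a'),\qquad n\gg0.
\end{equation}
This is antilinear in $a\in\HP(A)$, and linear in $a'\in\HP(A')$.

\begin{proposition}\label{th:h}
The form $h_K$ depends only on the quasi-isomorphism class of $K$, and is additive in $K$. Moreover:
\begin{enumerate}[label=(H\arabic*)]\itemsep.3em
\item\label{H1} It is natural for dg algebra maps in both variables.
\item\label{H2} If $K^{\mathrm{sw}}$ is $K$ regarded as an $A'\otimes A$-module, then $h_{K^{\mathrm{sw}}}(a',a)=(-1)^{|a||a'|}\overline{h_K(a,a')}$.
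\item\label{H3} $h_{K_1\otimes K_2}(a_1\times a_2,a_1'\times a_2')=(-1)^{|a_2||a_1'|}h_{K_1}(a_1,a_1')\,h_{K_2}(a_2,a_2')$.
\item\label{H4} If $A=\bC$, then $h_K(1,a')=\per_K(a')$.
\end{enumerate}
\end{proposition}

\begin{proof}
At first, keep the models fixed. The form is additive, changes sign under shifts, and is invariant under smooth deformations of $K$ and its metric. A mapping cone can be deformed to a direct sum. If $K$ is acyclic, Lemma \ref{th:curve} deforms it to a module with curvature $\sigma_0>0$; the series there are polynomials, for degree reasons. Then $h_K=0$ by \eqref{eq:accretive} and Lemma \ref{th:limit}. This proves invariance under quasi-isomorphisms.

For \ref{H2}, take the chain with $((\Phi')^n,\pi')$ on the left and $(\Phi^n,\pi)$ on the right. If the profile varies on the right, we can delete the left block. Since $\pi'K\simeq K$, the character gives $h_K$. If the profile varies on the left, we can delete the right block. Taking adjoints in \eqref{eq:twist} exchanges $\theta$ and $1-\theta$. So, up to pullback by $\pi$, what remains is the adjoint of the twisted chain defining $h_{K^{\mathrm{sw}}}$. Now apply Lemma \ref{th:properties}(ii).

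For \ref{H1}, let $\phi:A\to A_1$ be a dg algebra map, and let $\tilde\phi:P\to P_1$ represent $\iota_1\phi p$. Use \eqref{eq:slide} with $g=\pi_1\tilde\phi$. The right hand side computes $h$ for the pullback of $K$. By Lemma \ref{th:properties}(i), the left hand side gives $h_K(\phi_*a,a')$. The case $\phi=\mathit{id}$ shows independence of the model $P$. The corresponding statements in the second variable follow from \ref{H2}.

For \ref{H3}, use $P'_1\boxtimes P'_2$ as the model of $A_1'\otimes A_2'$, and $P_1\boxtimes P_2$ as that of $A_1\otimes A_2$. Apply \eqref{eq:slide} to $K_1\otimes K_2$, with first block $((\Phi_1\otimes\Phi_2)^n,g)$, where $g$ is the composition of \eqref{eq:milgram} and $\pi_1\otimes\pi_2$. The twisted chain on the left hand side is the tensor product of the twisted chains for $K_1$ and $K_2$. Now apply Lemma \ref{th:properties}(iii).

For \ref{H4}, take $P=\bC$ and $\Psi=\Pi$. The twisted chain is then homotopic to the tensor product of $K$ with Bott modules.
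\end{proof}

\section{The real structure\label{sec:proofs}}
The remaining arguments are formal.

\subsection{The involution}
We first remove the augmentations. Set $A_+=A\times\bC$, so that $\HP(A)$ is the kernel of $\HP(A_+)\to\HP(\bC)$. For general $A$ and $A'$, define $h_K$ by regarding $K$ as an $A_+\otimes A'_+$-module and restricting to those kernels. Proposition \ref{th:h} continues to hold.

A non-unital map $\phi$ induces a unital map $\phi_+$. The summand of $K$ on which $\phi(1)$ acts trivially is pulled back from $\bC$, so it does not contribute. Hence \ref{H1} holds for non-unital maps. A perfect $A$--$A_1$-bimodule $F$ factors as $A\to\mathrm{End}_{A_1}(A_1\oplus F)\leftarrow A_1$, where the second map is a Morita equivalence. Therefore, \ref{H1} holds for all perfect bimodules.

\begin{proof}[Proof of Theorem \ref{th:main}]
Define the even antilinear map $c$ by
\begin{equation}\label{eq:define-c}
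\per_\Delta(ca\times a')=h_\Delta(a,a')\quad\text{for all } a'\in\HP(A^{\mathrm{op}}).
\end{equation}
Any $A\otimes A'$-module $K$ with finite-dimensional cohomology is the pullback of $\Delta$ along a perfect bimodule in the second variable. So by \ref{H1},
\begin{equation}\label{eq:universal}
h_K(a,a')=\per_K(ca\times a').
\end{equation}
For a perfect bimodule $F$ from $A$ to $A_1$, apply this to the pullback $K$ of the diagonal $\Delta_1$. We get
\[
\per_{\Delta_1}(cF_*a\times a')=h_{\Delta_1}(F_*a,a')=h_K(a,a')=\per_{\Delta_1}(F_*ca\times a').
\]
Hence $c$ is natural. It is multiplicative by \ref{H3}, and is complex conjugation on $\HP(\bC)$ by \ref{H4}. Regarding $\Delta$ as a morphism $A\otimes A^{\mathrm{op}}\to\bC$, we conclude that
\[
\per_\Delta(ca\times ca')=\overline{\per_\Delta(a\times a')}.
\]
On the other hand, \ref{H2} and \eqref{eq:universal} say that $\per_\Delta(ca\times a')=\overline{\per_\Delta(a\times ca')}$. Together, these give
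\[
\per_\Delta(c^2a\times a')=\overline{\per_\Delta(ca\times ca')}=\per_\Delta(a\times a').
\]
Thus $c^2=1$, and (i) is proved.

Next, let $K$ be a family of $A$-modules over $\Sigma_0$. Regard it as a module over $\bC\otimes A$, and form $K\otimes\Delta$ over $A\otimes(A\otimes A^{\mathrm{op}})$. By \ref{H3} and \ref{H4}, equation \eqref{eq:universal} holds for this family. Pull back along the coevaluation $\bC\to A\otimes A^{\mathrm{op}}$. The result is $K$, now as a module over $A\otimes\bC$. Hence $h_K(a,1)=\per_K(ca)$. By \ref{H2} and \ref{H4}, $h_K(a,1)=\overline{\per_K(a)}$ as well.

For a projective variety $Y$, take $K$ to be the family of fibre functors along a smooth map $\Sigma_0\to Y$. Under the standard isomorphism $\HP(A)\cong H^*(Y;\bC)$ \cite{Weibel}, $\per_K$ is integration over $\Sigma_0$. Such cycles span the rational homology of $Y$. This proves (ii).

Statement (iii) is local on the curve, and we may replace $A$ by $A_+$. By Lemma \ref{th:model}, we can choose the models, the strict form of $\Delta$, and the data of Proposition \ref{th:family} over the coordinate ring. All estimates are uniform along a compact smooth path $t$. So the twisted chains form a smooth family of $\epsilon$-modules over $P_t^*\boxtimes P'_t$. Those models are pulled back from an algebraic family, over the product of the conjugate curve with the curve itself. By Lemma \ref{th:properties}(iv), $h_\Delta(a(t),a'(t))$ is constant for horizontal sections $a,a'$. The same holds for $\per_\Delta$. By \eqref{eq:define-c}, $ca(t)$ is horizontal.
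\end{proof}

\subsection{The quantum connection}
We use the following results of Pomerleano and Seidel. Let $\mathcal N$ be the part of $\bC[u^{\pm1}]\otimes_{\bZ[u]}\mathit{SH}^*_{u,q}(M,D)$ in a fixed degree. It is a module over the Weyl algebra generated by $q/u$ and the connection, and we write $q$ for $q/u$ from now on. Its Fourier--Laplace transform is the same module, with generators $t=\nabla_{\partial_q}$ and $\partial_t=-q$.
\begin{itemize}\itemsep.3em
\item $\mathcal N[q^{-1}]$ is isomorphic to $\mathcal Q$, the part of the quantum connection of the same parity \cite[Corollary 1.2.6 and Proposition 1.2.8]{PS24}.
\item $\mathcal N$ is holonomic. For some nonzero polynomial $p(t)$, there is a smooth and proper dg algebra over $\bC[t,1/p]$ whose periodic cyclic homology, in the appropriate parity and with its Gauss--Manin connection, is $\mathcal L=\mathcal N[1/p]$. This connection has regular singularities. See \cite{PS23} (the statement is summarized in Section 1.3 there), together with \cite[Section 10]{PS24}.
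\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:quantum}]
Part (i) follows from the second statement and Theorem \ref{th:main}(iii).

For (ii), let $\mathcal N_1\subset\mathcal N$ be the submodule of elements annihilated by a power of $p(t)$. The quotient $\mathcal N/\mathcal N_1$ embeds into $\mathcal L$, and contains the minimal extension $\mathcal L_{!*}$. Let $\mathcal N_2$ be the preimage of $\mathcal L_{!*}$, and set $\mathcal Q_i=\mathcal N_i[q^{-1}]$. The modules $\mathcal N_1$ and $\mathcal N/\mathcal N_2$ have finite support on the $t$-line, hence are sums of delta modules. After inverting $q$, the delta module at $\lambda$ becomes $\partial_q+\lambda$.

By (i), the perverse sheaf of the regular holonomic module $\mathcal L_{!*}$ is defined over $\bR$. The Stokes-filtered local system of its Fourier--Laplace transform is obtained from that perverse sheaf by a topological construction, which works over any coefficient field \cite{Malgrange,KKP,DHMS}. This gives a real Betti structure on $\mathcal Q_2/\mathcal Q_1$.
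\end{proof}

\begin{proof}[Proof of Corollary \ref{th:reducible}]
The connections $\partial_q+\lambda$ have real Betti structures, which proves the first assertion. Suppose that quantum multiplication by $c_1(M)$ has distinct eigenvalues. Each of them then occurs exactly once as an exponential factor at $\infty$. The Poincar\'e pairing identifies the dual of $\mathcal Q$ with its pullback under $q\mapsto-q$. So the annihilator of a subconnection yields another subconnection, with the complementary set of exponential factors. This is a complement to the first one.
\end{proof}

\end{document}
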